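# Conjugacy width and kick instability for lattices in division algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be a division algebra of large even degree $n$ over a number field, split at the archimedean places, and let $\Gamma$ be an arithmetic subgroup of $SL_1(D)$. Over $\mathbb Q$, such a group is a cocompact lattice in $SL(n,\mathbb R)$. We prove that there is a constant $C$ such that, for every $g\in\Gamma$, each element of the normal closure of $g$ is a product of at most $C$ conjugates of $g^{\pm1}$. There are three main consequences.

1) No element of $\Gamma$ is stably mixing, and boundedly many kicks undo an arbitrarily long evolution.

2) Every conjugation-invariant norm on $\Gamma$ is bounded, and is either discrete or precompact.

3) Every word has finite width in $\Gamma$.

The proof is unconditional. It uses ultrapowers, the affine sieve and genus theory.

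## 1. Introduction and main results

How many kicks are needed to undo a long stretch of motion? In a Fuchsian group the number typically grows linearly with time. We show that it is bounded for a family of cocompact lattices of higher rank coming from division algebras.

*1.1 Kicks and conjugacy classes*

Polterovich and Rudnick [PR] perturb the iterations of an element $h$ of a group $\Gamma$ by kicks $\phi_i\in\Gamma$ arriving with period $\tau\in\mathbb N$. The resulting evolution is
$$f^{(k)}(\tau)=\phi_kh^\tau\cdots\phi_1h^\tau .$$
Given a mixing action of $\Gamma$, they call $h$ *stably mixing* if, for all kicks taken from finitely many conjugacy classes, the evolution is mixing for all large $\tau$. They describe the stably mixing elements of Fuchsian groups by means of quasi-morphisms, and ask what happens in lattices of higher rank [PR, 1.8.D].

The evolution is a product of conjugates of the kicks, followed by $h^{\tau k}$. So the underlying question concerns products of conjugacy classes. Let $\mathrm{gcl}(g)$ consist of $1$ and the conjugates of $g^{\pm1}$. The *width* of $g$ is the least $C\le\infty$ such that $\mathrm{gcl}(g)^C$ is the normal closure of $g$.

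*1.2 The main theorem*

**Theorem 1.2.A.** *There is an absolute constant $n_0$ with the following property. Let $K$ be a number field and $D$ a central division algebra over $K$ of even degree $n\ge6$, split at all archimedean places. Assume that $n[K:\mathbb Q]\ge n_0$. Then for every arithmetic subgroup $\Gamma\subset SL_1(D)$ there is $C<\infty$ such that every element of $\Gamma$ has width at most $C$.*

These groups are irreducible cocompact lattices in $SL(n,\mathbb R)^a\times SL(n,\mathbb C)^b$, and they exist for every $K$ and $n$. The theorem proves Conjecture 1.1.2 of Avni and Meiri [AM] for them.

*1.3 Consequences*

**Corollary 1.3.A.** *Let $\Gamma$ be as in 1.2.A.*

*(i) For every $h\in\Gamma$ and every non-central $g\in\Gamma$ there are kicks $\phi_i\in\mathrm{gcl}(g)$, non-trivial only on a set of density zero, such that for every $\tau$ one has $f^{(k)}(\tau)=1$ for infinitely many $k$.*

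*(ii) Every conjugation-invariant norm on $\Gamma$ is bounded, and so is every sub-additive function in the sense of [PR]. In particular, every Hamiltonian action of $\Gamma$ is bounded in Hofer's metric.*

*(iii) Every conjugation-invariant norm on $\Gamma$ is discrete or precompact.*

*(iv) Every word has finite width in $\Gamma$.*

**Proof.** By Margulis' normal subgroup theorem, the normal closure $\Delta$ of a non-central $g$ has finite index.

For (i), list the periods so that each occurs infinitely often. When $\tau$ comes up, choose a very large $k$ with $h^{\tau k}\in\Delta$, and apply no further kicks until time $k-C$. The last $C$ kicks can be chosen to give $f^{(k)}(\tau)=1$.

For (ii), note that $\Gamma$ is a finite union of translates of $\mathrm{gcl}(g)^C$. For (iii), the ball of radius $C\|g\|$ contains $\Delta$. For (iv), take for $g$ a non-central value of the word, which exists for a non-trivial word because $\Gamma$ contains a non-abelian free group. $\square$

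*1.4 The method*

We show that a non-central normal subgroup $N$ of an ultrapower of $\Gamma$ contains a subgroup of finite index in a congruence subgroup.

Two conjugates of a quadratic subfield of $D$ generate a quaternion algebra over a field of large degree. In such an algebra, a sieve produces elements in prescribed cosets of $N$ whose discriminants have few new prime factors. The centralizers of these elements contain many independent units. Genus theory then forces one of the units to be a non-square at one of several primes fixed in advance. Conjugation by this unit compares $N$ with its conjugates under the commensurator.

*1.5 Discussion and open problems*

*1.5.A. Historical and bibliographical remarks.*

**Width.** Burger and Monod [BM] proved the vanishing of homogeneous quasi-morphisms in higher rank and asked about commutator width. Bounded groups were introduced by Burago, Ivanov and Polterovich [BIP], and the question for lattices appears in [GK]. The dichotomy in (iii) was introduced by Polterovich, Shalom and Shem-Tov [PSS]. For $SL(n,\mathbb Z)$, $n\geq 3$, these properties follow from bounded generation [CK], which fails for our groups [CRRZ].

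The closest earlier work is [AM]. Under the Generalized Riemann Hypothesis, it proves finite conjugacy width for many anisotropic spin groups in at least 17 variables.

**Tools.** The passage to an ultrapower follows Carter, Keller and Paige (see [Mo]) and [AM]. Section 4 follows [BMS] and the non-standard metaplectic kernel of [AM]. The sieve is that of [BGS] and [NS], and 6.1.A adapts an idea of Cao and Huang [CH]. Lemma 3.1.A adapts Wang's proof [Wa]. Additive relations were used to study quotients of $D^\times$ by Segev [Se]. Auxiliary primes are used in 5.2 in the manner of Mazur and Rubin [MR].

*1.5.B. What remains open.* We do not prove the conjecture of [AM] in general. The argument does not cover odd degree, small degree or unitary groups. We have not computed $n_0$.

**CONTENTS**

Section 2. Preliminaries.

Section 3. Subgroups of the rational points.

Section 4. Central extensions.

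Section 5. Quaternion algebras over fields of large degree.

Section 6. Proof of the main theorem.

## 2. Preliminaries

*2.1 Conventions*

Fix a non-principal ultrafilter. From now on fields, algebras, integers and neighbourhoods are *internal*, that is, ultraproducts of the usual ones. A *set of primes* is an ultraproduct of finite sets. Constant sequences are called *standard*. All degrees are standard, and the theorems of number theory apply coordinatewise. A prime is *large* if its residue characteristic is non-standard. There is a set of primes containing all primes that are not large.

Subgroups need not be internal. The words "generated", "finite" and "exponent" keep their ordinary meaning. Thus $x\in N$ does not imply $x^k\in N$ for non-standard $k$.

Let $A$ be a division algebra of degree $d\ge2$ over a number field $L$, split at the archimedean places, and let $G=A^1$ be its group of elements of reduced norm one. By strong approximation $G$ is dense in its group $G_{\mathbb A}$ of finite adelic points. A bar denotes closure in $G_{\mathbb A}$. An element is *deep* if it lies in a sufficiently small congruence subgroup.

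The letter $\Sigma$ denotes a set of primes containing those ramified in $A$. We write $\mathbb A^\Sigma$ for the finite adeles away from $\Sigma$. The term *$\Sigma$-open* refers to the topology defined by the primes in $\Sigma$.

*2.2 Locally normal subgroups*

**Lemma 2.2.A.** *Consider products of $C_d$ elements $g_1g_2^{-1}$, where $g_1,g_2$ are $V$-conjugates of $g$ and $C_d$ is a suitable constant depending only on $d$.*

*(i) If $V\subset G_p$ is an open subgroup and $g\in G_p$ is non-central, these products cover a neighbourhood of $1$.*

*(ii) Let $V=SL_d(\mathfrak o)$, where $\mathfrak o$ is a complete local ring whose finite residue field has characteristic greater than a constant depending on $d$. If $g\in V$ is non-scalar modulo the maximal ideal, these products cover $V$.*

**Proof.** The adjoint representation is irreducible. So there are conjugates $g_1,\dots,g_{d^2}$ of $g$ such that $(h_i)\mapsto\prod[h_i,g_i]$ is a submersion at $1$. This proves (i). In (ii) the same holds over the residue field, and Hensel's lemma covers the kernel of reduction. The finite quotient is covered by [LS]. $\square$

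Call $N\subset G$ *locally normal* if it is non-central and normalized by a congruence subgroup. The lemma shows that $\bar N$ is open, and that open subgroups of $G_{\mathbb A}$ have open commutator subgroups. Taking commutators, we see that a finite intersection of locally normal subgroups is locally normal. If $N$ is normalized by a $\Sigma$-open subgroup, then $\bar N\supset SL_d(\mathbb A^\Sigma)$, since it contains all elementary matrices.

Two subgroups have the same *germ* if they have the same deep elements. Choose a compact open subgroup $U=\prod U_p\subset\bar N$ such that $G\cap U$ normalizes $N$, and put
$$\varphi:G\cap U\longrightarrow Q(N)=(G\cap U)/(N\cap U).$$
Every class has arbitrarily deep representatives, so $Q(N)$ does not depend on $U$. Put
$$N^\sharp=\{x\in G:\ [x,\gamma]\in N\text{ for all sufficiently deep }\gamma\}.$$
This subgroup contains $N$, depends only on the germ of $N$, and is normal in the stabilizer of that germ.

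*2.3 The sieve*

**Lemma 2.3.A.** *Let $f$ be a polynomial on $A$ and $I$ a set of primes. Suppose that for $p\notin I$ a fixed order of $A$ is $M_d(O_p)$, and that $f$ is integral and not identically zero on $SL_d(\mathbb F_p)$. Prescribe non-empty open subsets of the local groups at $I$ and at all archimedean places but one. Then some $h\in G$ lies in these sets, is integral outside $I$, and has at most $\kappa(d,\deg f)$ primes outside $I$ dividing $f(h)$. The norms of these primes can be required to exceed any given bound.*

The constant does not depend on the field.

**Proof.** Work in one coordinate. Add to $I$ all primes of norm below a large bound, requiring that $f(h)$ be a unit at the new primes. The proportion of zeros of $f$ modulo $p$ is at most $c/Np$, with $c=c(d,\deg f)$. So the remaining primes satisfy a sieve dimension condition with constants depending only on $c$.

Let $w$ be the exceptional place, and let $a\in SL_d(L_w)$ have norm $X$. Among the $h$ in a congruence coset meeting the conditions at $I$, give $h$ the weight
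$$\int_{G_\infty}\psi_1(hga)\psi_2(g)\,dg .$$
Here the $\psi_i\ge0$ are fixed bump functions, right-invariant under a maximal compact subgroup at $w$, whose supports enforce the archimedean conditions.

The total weight of a residue class modulo a squarefree ideal $\mathfrak d$ is a matrix coefficient of $a$ on a congruence quotient. It equals its expected value up to $O(X^{-\theta})$, uniformly in the class and in $\mathfrak d$, with $\theta=\theta(d)>0$. For $d=2$ this follows from the Jacquet–Langlands correspondence and [GJ], and for $d\ge3$ from property (T).

There are at most $N\mathfrak d^{d^2}$ classes, so we have level of distribution $X^\delta$ with $\delta=\delta(d)>0$. For large $X$, the fundamental lemma of the sieve [FI] gives $h$ such that $f(h)$ has no prime factor outside $I$ of norm below $X^\epsilon$, where $\epsilon=\epsilon(d,\deg f)>0$. Finally, the part of $f(h)$ prime to $I$ has norm $O(X^{2\deg f})$. $\square$

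Put $\kappa=\kappa(2,4)$. We shall prove 1.2.A with $n_0=8\kappa+1$.

**Lemma 2.3.B.** *Let $d=2$, let $M$ be locally normal and let $\gamma\in G\cap\bar M$. Take a sufficiently large set of primes $I$ and a non-empty open set $W\subset G_I$ close to $1$. Then some $\gamma'\in\gamma M$ lies in $W$ and is integral outside $I$, and its discriminant $(\operatorname{tr}\gamma')^2-4$ is divisible by at most $\kappa$ primes outside $I$ and is negative at no more than one real place.*

**Proof.** Fix a non-central $g\in M$. We may assume that the primes outside $I$ are large, and that $g$ is integral with unit discriminant there. Choose a non-central $\gamma_1\in\gamma M$, integral outside $I$, with $\gamma_1g\in W$. Apply 2.3.A to
$$f(h)=\operatorname{tr}(\gamma_1hgh^{-1})^2-4,$$
with $h$ close to $1$ at $I$. If $\gamma_1$ is scalar modulo $p\notin I$, then $f$ is a non-zero constant modulo $p$. Otherwise the trace is non-constant, by irreducibility of the adjoint representation. At real places the trace is unbounded, so $f$ takes positive values. $\square$

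*2.4 Pairs of quadratic subfields*

Let $D$ be as in 1.2.A, with $n=2m$. Choose a standard biquadratic extension of $K$, split at the archimedean places and of local degree $4$ at the primes ramified in $D$. Its three quadratic subfields embed in $D$. Let $F=K(j)$, $j^2\in K$, be one of them. Its norm one group $F^1$ contains units of infinite order. Write $D=H\oplus H^\perp$, where $H$ commutes and $H^\perp$ anticommutes with $j$.

For $k\in D^\times$ put
$$j'=kjk^{-1},\qquad \beta=(jj'+j'j)/2j^2 .$$
The element $\beta$ commutes with $j$ and $j'$. Its reduced characteristic polynomial is the square of a polynomial $\chi$ of degree $m$. Call $k$ *generic* if $\chi$ is separable and $\chi(\pm1)\ne0$. In that case $j$ and $j'$ generate a quaternion algebra $B(k)$ over the field $K(\beta)$ of degree $m$. This algebra is the centralizer of $\beta$, so it is split at every place where $D$ is split.

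## 3. Subgroups of the rational points

**Theorem 3.A.** *Let $A$ be a quaternion algebra as in 2.1, or let $A=D$. A non-central subgroup $N\subset G$ normalized by a $\Sigma$-open subgroup of $G$ is $\Sigma$-open.*

In this section all topological terms refer to $\Sigma$.

*3.1 Commutators near the identity*

**Lemma 3.1.A.** *Let $A$ be a central simple algebra over $L$, split at the archimedean places. If $\mathcal U\subset A^\times$ is an open subgroup, then $[\mathcal U,\mathcal U]$ is open in $A^1$.*

**Proof.** We may take $\mathcal U=1+\mathfrak a$, where $\mathfrak a$ is a small scalar multiple of an order localized at $\Sigma$. The closure of $[\mathcal U,\mathcal U]$ is open in $A^1$. We must show that its image $C$ in $\mathcal U^{ab}$ is trivial. Write $\equiv$ for equality in $\mathcal U^{ab}$.

For $x,y\in\mathfrak a$ and $v=(1-y)^{-1}(1+x)$ we have
$$1+xy=(1-y)(1+vy)\equiv(1-y)(1+yv)=1+yx .$$
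This has two consequences.

(a) For $w\in A^\times$ one has $whw^{-1}\equiv h$ when $h$ is close to $1$, locally uniformly in $w$. Indeed, take $x=\lambda w^{-1}$ and $y=\lambda^{-1}w(h-1)$, with $\lambda$ a small scalar.

(b) The Whitehead determinant for a radical ideal [Va] is a homomorphism $1+M_r(\mathfrak a)\to\mathcal U^{ab}$ which multiplies the entries of diagonal matrices. Let $[L':L]=r$ and $\mathcal U'=1+\mathfrak a\otimes O_{L'}$. It follows that $\gamma^r\equiv1$ for $\gamma\in\mathcal U\cap[\mathcal U',\mathcal U']$.

By (a) and Gaussian elimination, the lemma passes from $A$ to $M_r(A)$. By (b), its validity for $A\otimes L'$ implies that $[L':L]$ kills $C$. It is therefore enough to treat division algebras of degree $\ell^a$ with $\ell$ prime, and then $\ell^a$ kills $C$. We use induction on $a$.

Represent a class in $C$ by $\gamma$ very close to $1$, such that $E=L(\gamma)$ is locally at $\Sigma$ very close to a fixed maximal étale subalgebra. Let $L'$ be the fixed field of a Sylow $\ell$-subgroup in the Galois closure of $E$. Then $EL'$ contains a cyclic extension $L_1/L'$ of degree $\ell$. A generator $\sigma$ of its Galois group is induced by some $w\in A\otimes L'$. Let $A_1$ be the centralizer of $L_1$.

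The local data at $\Sigma$ range over a compact set independent of $\gamma$, and by weak approximation we may assume the same of $w$. So the approximations that follow are uniform in $\gamma$.

The formula in Hilbert's Theorem 90 gives $\mathrm{Nrd}_{A_1}\gamma=\sigma(c)/c$ with $c$ close to $1$. By the Hasse–Schilling theorem and weak approximation, $c=\mathrm{Nrd}_{A_1}h$ with $h$ close to $1$. Now $[w,h]\in[\mathcal U',\mathcal U']$ by (a), and $\gamma[w,h]^{-1}\in A_1^1$ lies in this group by induction. Since $[L':L]$ is prime to $\ell$, (b) gives $\gamma\equiv1$. $\square$

*3.2 Producing unipotent operators*

Let $B$ be a quaternion algebra as in 2.1 and $E\subset B$ a quadratic extension of its centre $L$. View $B$ as a right $E$-space. Left multiplication $b\mapsto l_b$ embeds $B^\times$ in $GL_2(E)$.

**Lemma 3.2.A.** *Let $\mathcal G\subset GL_2(E)$ be a subgroup normalized by an open subgroup $\mathcal U\subset B^\times$. Suppose that it contains elements outside $B^\times E^\times$ arbitrarily close to $1$. Then $\mathcal G$ contains an open subgroup of $SL_2(E)$.*

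**Proof.** Put $J=\mathcal G\,\mathcal U$. Let $(x,y)$ be the $E$-component of $\bar xy$, where the bar is the standard involution, and let $1,w$ be an orthogonal basis for this hermitian form. Its group of similitudes is $B^\times E^\times$. Take $g\in\mathcal G$ close to $1$ and outside this group. Then
$$(gx,gy)=(x,\alpha y+vy\theta)$$
with $\alpha\in L$ and non-zero pure quaternions $v\in B$, $\theta\in E$.

For $b\in\mathcal U$, the operator $p_b=l_{g(b)}^{-1}\,g\,l_b\in J$ fixes $1$. Write $p_b(w)=\omega+wz$. Computing $\omega=(p_b1,p_bw)$ and $z=\det p_b$ gives
$$\omega/z=(1,\,b^{-1}vb\,w\theta)/\det g .$$
The right side is the value at $b^{-1}vb$ of an $L$-linear surjection from the pure quaternions onto $E$. Fix $\xi\in(E\cap\mathcal U)\setminus L$. The commutator $[p_b,l_\xi]$ is upper unipotent with entry $(1-\xi/\bar\xi)\omega/z$.

Let $R\subset M_3(L)$ be the ring generated by the adjoint action of $\mathcal U$. We claim that $R$ is open. It spans $M_3(L)$, so the Capelli polynomial, which is multilinear and alternates in nine variables $x_i$, has a non-zero value $c$ on $R$. For $r\in R$, Razmyslov's identity gives
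$$3\operatorname{tr}(r)\,c=\sum_i c(\dots,rx_i,\dots)\in R .$$
For a pure quaternion $x$ we have $\operatorname{tr}\mathrm{Ad}(1+x)=4/(1+\mathrm{Nrd}\,x)-1$. By Hasse–Minkowski and weak approximation, these values for small $x$ cover a non-empty open subset of $L$. So $R$ contains all small scalar multiples of $c$. As $RcR$ spans $M_3(L)$, the claim follows.

Hence $J$ contains a neighbourhood of $1$ in the upper unipotent group, and by conjugation in a second root group. These generate an open subgroup of $SL_2(E)$, which normalizes $\mathcal G$.

Take a non-central $g_1\in\mathcal G\cap SL_2(E)$ and a line $\ell$ that it moves. Let $s\neq 1$ be an element of $SL_2(E)$ close to $1$ that preserves $\ell$ and $g_1^{-1}\ell$. Then $[g_1,s]\in\mathcal G$ preserves $\ell$ with eigenvalue other than $\pm1$. Its commutators with unipotent elements of $J$ cover a neighbourhood of $1$ in the root group of $\ell$. Two such lines finish the proof. $\square$

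*3.3 Operators preserving cosets*

Suppose that a non-central $N\subset G$ is normal in an open subgroup $\mathcal U=1+\mathfrak a$ of $A^\times$. For $a\in\mathcal U$ put $Z(a)=\{z\in\mathcal U:[z,a]\in N\}$. Let $\mathcal G_a$ be the group of additive automorphisms of $A$ that map each coset $Z(a)h$, $h\in\mathcal U$, onto itself.

This group contains the left multiplications by $Z(a)$, and it is normalized by the right multiplications by $\mathcal U$. For $y\in N$ and a small scalar $\lambda$, it also contains
$$h\longmapsto h-\lambda ahy=(1-\lambda a\,hyh^{-1})\,h. \tag{3.3.A}$$
Indeed, this operator maps $\mathcal U$ onto itself, and the factor in parentheses commutes with $a\,hyh^{-1}\in aN$.

If the $\mathcal G_a$-orbit of $1$ is a neighbourhood of $1$, then $Z(a)$ is open. It then contains the closure $\mathcal U'$ of the group generated by $N$ and the scalars in $\mathcal U$. The subgroup $\mathcal U'$ is open and independent of $a$.

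*3.4 Proof of 3.A for quaternion algebras*

First suppose that $N$ is as in 3.3. For non-central $a$ and $y$, the operators (3.3.A) are linear for left multiplication by $E=L(a)$. They lie outside $E^\times A^\times$, since $1\otimes1-\lambda a\otimes y$ is not a pure tensor. Lemma 3.2.A, with the sides reversed, shows that $Z(a)$ is open. Hence $[\mathcal U',\mathcal U]\subset N$, and 3.1.A applies.

In general we may assume that $N$ is normal in $\mathcal U^1=\mathcal U\cap G$, with $\mathcal U$ stable under the involution. The conjugate $N^z$ depends only on the class of $z\in\mathcal U$ in the elementary abelian $2$-group $\mathcal U/\mathcal U^1(\mathcal U\cap L)$. Let $\mathcal U_2$ be a much smaller open subgroup. By the first case, it suffices to show that $\bigcap_{z\in\mathcal U_2}N^z$ is non-central.

Take $z_0,\dots,z_\kappa\in\mathcal U_2$. Let $M$ be the intersection of the $N^z$ over all their subproducts $z$. By 2.3.B, a deep $\gamma\in N$ can be changed modulo $M$ so that $E=L(\gamma)$ has the following properties:

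- it splits at $\Sigma$ and wherever some $\mathrm{Nrd}\,z_i$ is not a unit;
- it splits at all real places but at most one;
- it has at most $\kappa$ ramified primes.

By Hilbert reciprocity and Hasse's theorem, some non-empty subproduct $z$ satisfies $\mathrm{Nrd}\,z=N_{E/L}\xi$. By weak approximation we may take $\xi\in\mathcal U$. Then $\gamma\in N^\xi=N^z$.

A group covered by $r$ subgroups has one of them of index at most $r$ (Neumann's lemma). So for one of these $z$, the germ of $N\cap N^z$ has index less than $2^{\kappa+1}$ in the germ of $N$.

The groups $N\cap N^z\supset[N,N^z]$ have closures containing one open subgroup $O\subset G$, independent of $z$ and normalized by $\mathcal U$. Thus $N_1=N\cap O$ satisfies $[N_1:N_1\cap N^z]<2^{\kappa+1}$. Let $N_2$ be generated by the commutators of $N_1$ with the $(2^{\kappa+1})!$-th powers in $\mathcal U^1$. It is non-central, independent of the $z_i$, and contained in $N^z$.

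Choose a maximal family in $\mathcal U_2$ having no non-empty subproduct $z$ with $N_2\subset N^z$. It has at most $\kappa$ members. For each $z\in\mathcal U_2$, some subproduct $w$ of the family satisfies $N_2\subset N^{zw}$. So the finite intersection $\bigcap_wN_2^w$ lies in every $N^z$. $\square$

*3.5 Proof of 3.A for $D$*

The group $N$ contains a generic $k$. For $f\in F^1$ close to $1$, it contains $[k,f]\in B(k)^1$. By 3.4, $N\cap B(k)^1$ is open in $B(k)^1$. Hence $N$ contains an open subgroup $T_0\subset F^1$.

We claim that $hT_0h^{-1}\subset N$ for all $h\in D^\times$ close to $1$. After multiplying $h$ by an element normalizing $N$, we may assume it generic. The group $N\cap B(h)^1$ is open by 3.4. Its closure is normalized by the local element $(j'j^{-1})^{1/2}$, which is close to $1$ and conjugates $j$ to $j'$. This proves the claim.

We may therefore assume that $N$ is as in 3.3 and contains $T_0$. Let $w\in H^\perp$ be small and in general position. Then $j$ and $w$ generate a quaternion algebra $B$ over the field $L=K(w^2)$ of degree $m$. Put $E=LF$ and $a=1+w$. Since $N\cap B^1$ is open, $Z(a)$ contains an open subgroup of $B^\times$.

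Left multiplication by $B$ and right multiplication by $F$ give an action of $B\otimes_KF=M_2(E)$ on $D$. This algebra contains the operators (3.3.A) with $y\in T_0$, and the projections $\pi,\pi^\perp$ onto $H,H^\perp$. By 3.2.A,
$$1+l_x\pi,\quad 1+l_x\pi^\perp\ \in\ \mathcal G_a \tag{3.5.A}$$
for all small $x\in wE$.

We may conjugate $x$ by $N\cap H$. The Zariski closure of this group is normal and non-central in $H^\times$, and contains $F^1$. So it contains $H^1F^1$, which acts irreducibly on $H^\perp$ over $K$. Adding finitely many conjugates gives (3.5.A) for all small $x\in H^\perp$.

Fix a small $x\ne0$. Three such operators take $1$ to $1+x'x+x+x''(1+x'x)$, and these points cover a neighbourhood of $1$. Thus $[a,\mathcal U']\subset N$.

The subgroup $Z=\{a\in\mathcal U:[a,\mathcal U']\subset N\}$ therefore contains $1+w$ for all small $w$ in general position. The identity
$$(1+w)(1+w')=(1+ww')\bigl(1+(1+ww')^{-1}(w+w')\bigr)$$
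shows that it contains the elements of $H$ in general position near $1$, and hence those of $D$. So $Z$ is open, and 3.1.A applies to $Z\cap\mathcal U'$. $\square$

## 4. Central extensions

*4.1 The construction*

Let $A$ be as in 3.A, and let $N$, $U$, $Q=Q(N)$ be as in 2.2. Put $\bar{\mathfrak G}=U_\Sigma\times SL_d(\mathbb A^\Sigma)$ and $\mathfrak G=G\cap\bar{\mathfrak G}$. Assume that $\mathfrak G\subset N^\sharp$.

Complete $\mathfrak G$ with respect to the intersections of $N$ with congruence subgroups, and keep the part lying over $\bar{\mathfrak G}$. As in [BMS], we get a topological central extension with discrete kernel
$$1\to Q\to\tilde{\mathfrak G}\to\bar{\mathfrak G}\to1 .$$
It has a splitting $s$ over $\mathfrak G$. The closure of $N\cap U$ gives a continuous splitting $\sigma$ over $U$. On $G\cap U$ we have $s=\varphi\,\sigma$.

For commuting $a,b\in\bar{\mathfrak G}$, let $\langle a,b\rangle\in Q$ be the commutator of their lifts. This pairing is bimultiplicative, invariant under conjugation and locally constant in each variable. It is trivial on $\mathfrak G$ and on $U$.

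Write $\langle a,b\rangle_P$ for the pairing of the components at a set $P$ disjoint from $\Sigma$. Since $SL_d(L_P)$ is perfect, the pairing is the product of its parts at $P$ and away from $P$. The *support* of $a$ is the set of primes with $a_p\notin U_p$.

*4.2 Symbols*

Enlarge $\Sigma$ so that the other primes are large and have $U_p=SL_d(O_p)$. Let $Q_1$ be generated by the $\langle t,t'\rangle$ with $t,t'$ diagonal in $SL_d(\mathbb A^\Sigma)$.

**Lemma 4.2.A.** *If $d\ge5$, then $Q=Q_1$. If $d=2$, then $Q/Q_1$ has exponent dividing $4$.*

**Proof.** In the $\mathbb Q$-algebra $R=\mathbb A^\Sigma$, finitely many polynomials that each take a unit value do so at a common point. Van der Kallen [vdK] extended the Steinberg–Matsumoto theory to such rings. In particular, any central extension of $SL_d(R)$ has a subgroup mapping onto $SL_d(R)$ whose kernel is generated by the symbols
$$c(a,b)=h(a)h(b)h(ab)^{-1},\qquad a,b\in R^\times .$$
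Here $h(a)$ is Steinberg's lift of $\mathrm{diag}(a,a^{-1},1,\dots,1)$, and the usual identities hold.

Modulo the symbols, our extension thus splits over $SL_d(R)$. By perfectness, this splitting agrees with $\sigma$ on $\prod_{p\notin\Sigma}U_p$ and commutes with $\sigma(U_\Sigma)$. Comparing it with $s$ extends $\varphi$, modulo symbols, to $\mathfrak G$. By 3.A, $[\mathfrak G,\mathfrak G]$ contains all deep elements. Hence the symbols generate $Q$. For $d\ge5$ they are commutators of lifts of diagonal matrices.

For $d=2$ we use
$$c(a,b^2)=[h(a),h(b)],\qquad c(a,bb'^2)=c(a,b)c(a,b'^2),$$
$$c(a,b)=c(a,-ab)=c(a,(1-a)b).$$
Modulo $Q_1$, the $h(a)$ commute and $c$ depends only on square classes. Write $-1=x^2+y^2$ with $x,y\in R^\times$. Taking $a=-y^2/x^2$ gives $c(-1,b)=c(-1,-b)$. The cocycle identity for $(-1,-1,b)$ then gives $c(-1,b)^2=1$. As $c(b,b)=c(b,-1)$, each $h(b)$ has order dividing $4$ modulo the subgroup $h(R^{\times2})$. Thus $c(a,b)^4=1$. $\square$

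**Lemma 4.2.B.** *Let $t,t'$ be diagonal with supports in $P$. Let $T\subset G$ be a maximal torus which splits at $P$ and has weak approximation. Then*
$$\langle t,t'\rangle=\langle y,u\rangle_{P'},$$
*where $y\in T\cap\mathfrak G$ has support in $P\sqcup P'$ and $u\in T_{P'}\cap U$. The set $P'$ can be chosen to avoid any given set of primes.*

**Proof.** Conjugate $t_P,t'_P$ into $T_P$. Choose $z\in T\cap\mathfrak G$ close to $t$ at $P$. Then choose $y\in T\cap\mathfrak G$ close to $t'$ at $P$, and close to $1$ on the rest of the support of $z$ and on the primes to be avoided. Let $P'$ be the support of $y$ outside $P$. Then $1=\langle z,y\rangle=\langle t,t'\rangle\langle z,y\rangle_{P'}$. $\square$

## 5. Quaternion algebras over fields of large degree

*5.1 The statement*

In this section $A=B$ is a quaternion algebra, and $\Sigma_B$ is its set of ramified primes.

**Theorem 5.1.A.** *Suppose that $L$ has more than $2\kappa$ archimedean places. Let $N$ be non-central and normalized by a congruence subgroup $\Lambda=G\cap\prod\Lambda_p$. At the dyadic and ramified primes, let $\Lambda_p$ have index at most a standard $\nu_0$ in a maximal compact subgroup. Then $N^\sharp$ is $\Sigma_B$-open, and $Q(N)$ is killed by a standard integer $e$ depending only on $[L:\mathbb Q]$ and $\nu_0$.*

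Put $\nu=2\nu_0!$ and $r_0=2[L:\mathbb Q]$. Choose $U\subset\bar N\cap\bar\Lambda$, and choose $\Sigma$ as in 4.2. Call $p\notin\Sigma$ *admissible* if $Np\equiv1\pmod{4\nu}$. Let $o$ be the vertex fixed by $U_p$ in the tree of $SL_2(L_p)$.

*5.2 A unit which is not a local square*

Let $P$ consist of $r_0$ admissible primes. For each $p\in P$ choose a neighbour $m_p$ of $o$. Identify the neighbours of $m_p$ with $\mathbb P^1(\mathbb F_p)$ so that $o=0$. Define $\Lambda'$ by replacing $\Lambda_p$ with the stabilizer of $m_p$ for $p\in P$.

**Lemma 5.2.A.** *Let $M$ be locally normal and $\gamma\in G\cap\bar M$. For $p\in P$ choose a reflection $\rho_p(x)=c_p-x$ of $\mathbb P^1(\mathbb F_p)$. Then an element of $\gamma M$ commutes with some $\eta\in\Lambda'$ which acts as $\rho_p$ for $p$ in a non-empty subset of $P$, and trivially for the other $p\in P$.*

**Proof.** The proof has three steps.

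1) *Auxiliary primes.* Let $W$ and $C$ be the kernel and cokernel of
$$L^\times/L^{\times2}\longrightarrow\bigoplus_{p\nmid2,\ p\notin P}\mathbb Z/2\ \oplus\ \bigoplus_{p\in P}L_p^\times/L_p^{\times2}.$$
If $P$ were empty, $\dim W-\dim C$ would be the number of archimedean and dyadic places, which is at most $r_0$. Each prime of $P$ lowers this difference by one. So $\dim W\le\dim C$.

By Chebotarev's theorem there is a set $R$ of $\dim W$ primes outside $\Sigma\cup P$ whose classes in $C$ are independent and whose residue characters on $W$ are independent. Indeed, at each step the Frobenius must avoid two proper subgroups, and these cannot cover a group.

2) *The torus.* Apply 2.3.B with $I\supset\Sigma\cup P\cup R$. Prescribe the centralizer of $\gamma'$ locally as follows, up to conjugation by elements close to $1$.

- At $p\in P$, it is split, its apartment contains $m_p$, and its reduction contains a lift of $\rho_p$.
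- At $p\in R$, it is ramified.
- At dyadic primes and primes in $\Sigma_B$, it is unramified, and its compact part lies in the given maximal compact subgroup.
- At the other $p\in I$, it is unramified and its number of points over $\mathbb F_p$ is $2$ modulo $4$. One of $Np\pm1$ has this form.

Call the at most $\kappa$ primes outside $I$ dividing the discriminant *extra*. Put $E=L(\gamma')$, and let $\mathcal E$ be its group of units of norm one over $L$. All archimedean places but at most one split in $E$, and $-1\in\mathcal E$. So $\dim\mathcal E/\mathcal E^2>2\kappa$.

3) *The unit.* For $\eta=z/\bar z\in\mathcal E$ put $\delta(\eta)=z\bar z\in L^\times/L^{\times2}$. This is injective on $\mathcal E/\mathcal E^2$, because $z\bar z=c^2$ gives $\eta=(z/c)^2$. The ideals $(z)$ and $(\bar z)$ coincide, so $\delta(\eta)$ has even valuation wherever $E$ is unramified.

At each extra prime $q$, require that $\delta(\eta)$ have even valuation and that $\eta\in\Lambda_q$. Each requirement costs at most one dimension in $\mathcal E/\mathcal E^2$, since the compact part of $E_q^1$ has cyclic $2$-part. Hence some such $\eta$ has $\delta(\eta)\ne1$.

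Suppose that $\delta(\eta)$ is a square at every $p\in P$. Independence in $C$ shows that its valuations at $R$ are even, so it lies in $W$. A norm of even valuation from a tamely ramified quadratic extension is a square. So $\delta(\eta)$ is a square at $R$, and therefore $\delta(\eta)=1$, a contradiction.

It follows that the eigenvalues of $\eta$ are non-squares modulo some $p\in P$. By the choices in step 2, there is an odd $k$ such that $\eta^{\nu k}$ lies in $\Lambda'$ and has $2$-power order modulo each prime of $P$. One of these orders is at least $4$, because $Np\equiv1\pmod{4\nu}$. Square repeatedly until the largest order is $4$. $\square$

*5.3 Good primes*

For $y\in\prod_{p\in P}\mathbb P^1(\mathbb F_p)$, choose $x\in G$ with $xo=y$ and $x\in\Lambda_q$ for $q\notin P$. The group $N_y=xNx^{-1}$ does not depend on $x$. For $\eta\in\Lambda'$ we have $\eta N_y\eta^{-1}=N_{\eta y}$.

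Let only the coordinate of $y$ at $p$ vary, the others being $0$. By double transitivity, the germs of these $N_y$ are all equal or all distinct. In the first case call $p$ *good*. This does not depend on $m_p$ or on the rest of $P$.

**Lemma 5.3.A.** *Fewer than $r_0$ admissible primes fail to be good.*

**Proof.** Suppose that no prime in $P$ is good. Put $a=r_02^{r_0}+1$ and fix a standard $b>2^{r_0^2}$. Let $M$ be the intersection of the $N_y$ over the finite box of points with integer coordinates of absolute value at most $b\,a!+2a$.

Let $\gamma\in N_0$ be deep. For each $c\in\{1,\dots,a\}^P$, Lemma 5.2.A gives a non-empty $P(c)\subset P$ such that, inside the box, the condition $\gamma\in N_y$ is invariant under reflecting the coordinates in $P(c)$.

By the pigeonhole principle, two vectors $c,c'$ differ in just one coordinate $p$ and satisfy $p\in P(c)=P(c')$. Composing their reflections gives a translation by $c_p-c'_p$ in this coordinate alone. So $\gamma$ belongs to the intersection $M_p$ of the groups $N_y$ with $y_p=0,a!,\dots,b\,a!$ and all other coordinates zero.

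We now work with germs. By Neumann's lemma, some $M_p$ has index at most $r_0$ in $N_0$. For this $p$, the product $N_0N_y$ is independent of $y\ne0$, because $N_0$ contains elements carrying any such $y$ to any other. Interchanging $0$ and $y$ gives
$$[N_0N_y:N_0]=[N_0:N_0\cap N_y]\le r_0 .$$
Thus $N_0N_y/M_p$ has order at most $r_0^2$ and has more than $b$ distinct subgroups. This is impossible. $\square$

*5.4 Moving along a torus*

From now on replace $\Lambda$ by $G\cap U$ and $N$ by $N\cap U$. Put $Q=\Lambda/N$, and let $N^+=N^\sharp\cap\Lambda$ be the preimage of the centre of $Q$. Choose a congruence subgroup $\Lambda_1$ whose closure lies in $[U,U]$ and agrees with $U$ outside $\Sigma$.

Let $p$ be good and let $y$ be at distance $2$ from $o$. There is $x_y\in N^\sharp$, lying in $U$ away from $p$, with $x_yo=y$. Indeed, we can take it in $N_{y'}$, where $y'$ is a third neighbour of the midpoint. For $\gamma\in\Lambda$ fixing $y$, put
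$$\theta_y(\gamma)=\varphi(\gamma^{-1}x_y^{-1}\gamma x_y).$$
This is a homomorphism into the centre of $Q$, trivial on deep elements. It extends to the closure of its domain, and on $\Lambda_1$ it depends only on the component at $p$.

Let $\gamma\in\Lambda_1$ be non-central, $E=L(\gamma)$ and $T=E^1$. Let $\mathfrak p$ be a prime of $E$ over a good prime $p$ which splits in $E$ and does not divide the discriminant of $\gamma$. Let $\varpi$ be a uniformizing idele at $\mathfrak p$. Then $y=(\varpi/\bar\varpi)o$ is at distance $2$ from $o$. Say that $\mathfrak p$ *represents* $t\in T_{\mathbb A}$ if
$$t\in T\cdot(\varpi/\bar\varpi)\cdot(T_{\mathbb A}\cap U).$$
In that case every $x\in G\cap tU$ has the form $zx_y\lambda$ with $z\in T$ and $\lambda\in\Lambda$. Therefore
$$\varphi(x^{-1}\delta x)=\varphi(\lambda^{-1}\delta\lambda)\,\theta_y(\delta)\qquad(\delta\in T\cap\Lambda_1). \tag{5.4.A}$$

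By class field theory, Chebotarev's theorem and 5.3.A, the element $z/\bar z$ is represented whenever the Artin symbol of the idele $z$ fixes the $4\nu$-th roots of unity. In particular, every square $t^2=t/\bar t$ is represented.

**Lemma 5.4.B.** *Let $N_1$ be $N$ or $N^+$, and let $r$ be standard. Suppose that $\gamma$ and $x^{-1}\gamma x$ are conjugate in $\Lambda/N_1$ for all $\gamma$ as above, all $t\in T_{\mathbb A}$ and all $x\in G\cap t^rU$. Then $N_1^\sharp$ is $\Sigma_B$-open, and $\Lambda/N_1$ is abelian of exponent dividing $4r$.*

**Proof.** Let $x=x_1^r$ with $x_1\in G$ non-central. Change a deep $\gamma\in N_1$ modulo $N_1\cap xN_1x^{-1}$ so that its torus is very close to that of $x_1$ at the primes where $x_1\notin U_p$. Then $x\in t^rU$ for some $t\in T_{\mathbb A}$, and so $\gamma\in xN_1x^{-1}$.

Thus all $r$-th powers stabilize the germ of $N_1$. They generate a $\Sigma_B$-open subgroup by 3.A. A second application of 3.A shows that $N_1^\sharp$ is $\Sigma_B$-open. It contains $N_1$, hence $\mathfrak G$, and Section 4 applies.

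The hypothesis now says that $\langle t,\gamma\rangle^r=1$ for all $t\in T_{\mathbb A}$ that are trivial at $\Sigma$. In 4.2.B, approximate $u$ at $P'$ by some $\gamma\in\Lambda_1$ whose torus is close to the given one. It follows that $r$ kills $Q_1$. Now use 4.2.A. $\square$

*5.5 Proof of 5.1.A*

By (5.4.A), Lemma 5.4.B applies to $N^+$ with $r=2$. Hence $Q$ has nilpotency class at most $2$, and $[Q,Q]$ has exponent dividing $8$.

We next bound the order of $\theta_y(\gamma)$. Let $\mathfrak p$, $\varpi$, $y$ be as in 5.4. For some $k=(Np-1)Np^a$, the map $\theta_y$ kills $\gamma^{ik}$ for every internal $i$.

Consider the ideles $z=\varpi u$, where $u\in\hat{\mathbb Z}^\times$ and $u\equiv1\pmod{4\nu}$. They all have $z/\bar z=\varpi/\bar\varpi$, while their cyclotomic characters vary by the factor $u^{[E:\mathbb Q]}$. For a rational prime $\ell$, let $a_\ell$ be the least exponent such that this factor is non-constant modulo $\ell^{a_\ell}$. The number $e_1=\prod\ell^{a_\ell-1}$ is standard and depends only on $[L:\mathbb Q]$ and $\nu$.

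Chebotarev's theorem gives a second prime $\mathfrak p'$ representing $\varpi/\bar\varpi$, prime to $k$, with $Np'\not\equiv1\pmod{\ell^{a_\ell}}$ for every $\ell\mid k$. For the corresponding $k'$ we have $\gcd(k,k')\mid e_1$. By (5.4.A), $\theta_y$ and $\theta_{y'}$ agree on $T\cap\Lambda_1$ modulo $[Q,Q]$. Writing $e_1=ik+i'k'$ gives $\theta_y(\gamma)^{8e_1}=1$.

Put $e_2=8e_1$. The group $T(O_p)$ is generated by elements that are non-scalar modulo $p$, and each can be approximated by some $\gamma\in\Lambda_1$. So $\theta_y$ kills the $e_2$-th powers in $T(O_p)$.

Finally, let $r=2(e_2^2)!$. The Artin symbol of $t^{r/2}$ is trivial on every abelian extension of $E$ of degree at most $e_2^2$. So $t^r$ is represented by a prime that splits completely in $E(\mu_{e_2},\gamma^{1/e_2})$. For this prime $\theta_y(\gamma)=1$. By (5.4.A), Lemma 5.4.B applies to $N$. $\square$

## 6. Proof of the main theorem

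Now $A=D$. Until 6.5, $\Gamma=G\cap\prod\Gamma_p$ is the ultrapower of the norm one group of a standard order.

**Theorem 6.A.** *If $N$ is a non-central normal subgroup of $\Gamma$, then $Q(N)$ is finite.*

*6.1 Avoiding a subset of codimension two*

**Lemma 6.1.A.** *Let $Y$ be a closed subscheme of $G$ whose generic fibre has codimension at least $2$. Suppose that $G$ has good reduction and $G(\mathbb F_p)\not\subset Y$ for $p\notin I$. Then each non-empty open $W\subset G_I$ contains some $k\in G$ which is integral and outside $Y$ modulo every $p\notin I$.*

**Proof.** Work in one coordinate. Let $f_0\ne0$ be a function on $G$ vanishing on $Y$. A finite product of conjugates of $F^1$ is Zariski dense in $G$. Substituting rapidly increasing powers of one variable $s$ gives a curve $c:F^1\to G$, with $c(1)=1$, on which no non-zero function of degree at most $\deg f_0$ vanishes. Also, by dimension, some $f\neq0$ vanishes at all $k$ such that $c(s)k\in Y$ for some $s$.

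Both statements hold modulo almost all primes. Add the exceptional primes to $I$, with local conditions that avoid $Y$. Then there is $C$ such that, for $p\notin I$ and any integral $k$, at most $C$ residues $s$ have $c(s)k\in Y$ modulo $p$.

Take $W$ compact, and choose a unit $\varepsilon\in F^1$ of infinite order with $c(\varepsilon^i)W=W$ for all $i$. By 2.3.A, choose $k\in W$ such that $f(k)$ has at most $\kappa'=\kappa(n,\deg f)$ prime factors outside $I$, with $\varepsilon$ of order greater than $C\kappa'$ modulo each. One of the elements $c(\varepsilon^i)k$, $0\le i\le C\kappa'$, works. $\square$

*6.2 Adapted elements*

Let $\Sigma_0$ be a standard set of primes, including the dyadic ones, outside which the order is $M_n(O_p)$ and $j$ is a unit in it. For $p\in\Sigma_0$, let $B^0_p$ be the completion of a fixed standard $B(k)$. For $p\notin\Sigma_0$, choose an integral basis in which $j$ has diagonal $2\times2$ blocks, and let $B_p^0=M_2(K_p)^m$.

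Let $I$ contain $\Sigma_0$ and all primes that are not large. Let $W$ be a small neighbourhood of $1$ in $D_I^\times$. Call a generic $k\in\Gamma$ *adapted* if:

(a) at $I$ one has $j'=cb_0jb_0^{-1}c^{-1}$, with $c\in H_I\cap W$ and $b_0\in(B^0_I)^1\cap W$;

(b) modulo each $p\notin I$, neither $1$ nor $-1$ is a multiple root of $\chi$.

Condition (a) gives $B(k)_I=cB^0_Ic^{-1}$. The centre of $B(k)$ has at least $n[K:\mathbb Q]/4>2\kappa$ archimedean places. So whenever (a) holds at $\Sigma_0$, Theorem 5.1.A applies to non-central normal subgroups of $\Gamma\cap B(k)^1$, *with one standard $e$ independent of $k$*.

**Lemma 6.2.A.** *Every sufficiently deep $k$ is a product of two adapted elements.*

**Proof.** At a generic $b_0$, the map $(c,b_0)\mapsto cb_0jb_0^{-1}c^{-1}$ is a submersion onto the conjugacy class of $j$. Indeed, the $H^\times$-orbits have codimension $m$, and $b_0$ varies the $m$ roots of $\chi$. So (a) holds near $b_0^{\pm1}$, for a fixed generic $b_0$ close to $1$.

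Let $Y$ be the locus where (b) fails. Over an algebraic closure, write $k$ in blocks according to the eigenspaces of $j$. Up to constants,
$$\chi(-1)=\det k_{11}\det k_{22},\qquad\chi(1)=\det k_{12}\det k_{21}.$$
Each minor defines an irreducible hypersurface, which contains a point of $SL_2^m$ outside $Y$. So $Y$ has codimension at least $2$. Apply 6.1.A to $Y\cup kY^{-1}$ to get $k_1$ near $b_0$. Then $k_1$ and $k_1^{-1}k$ are adapted. $\square$

**Lemma 6.2.B.** *Let $k$ be adapted, $p\notin I$ and $\mathfrak o_p=O_p[\beta]$. Then $B(k)_p\cap M_n(O_p)$ has a subring $M_2(\mathfrak o_p)$ containing $j$ and $j'$, and these two elements are conjugate under $SL_2(\mathfrak o_p)$.*

**Proof.** Decompose $\mathfrak o_p$ into local rings. On a factor where $\beta^2-1$ is a unit, $j$ and $j'$ generate an Azumaya algebra, which is a matrix algebra. By (b), any other factor is $O_p$ and cuts out a summand of rank $2$ in $O_p^n$. There we take the endomorphism ring of that summand.

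Two embeddings of the étale algebra $\mathfrak o_p[j]$ are conjugate under $GL_2(\mathfrak o_p)$. Its norm is surjective on units, so they are conjugate under $SL_2(\mathfrak o_p)$. $\square$

*6.3 Centrality*

1) *The group $N$ contains a non-central unit of $F^1$.* Choose a generic $k\in N$ satisfying (a) at $\Sigma_0$, and a unit $\varepsilon\in F^1\cap\Gamma$ of infinite order. Then $[k,\varepsilon]\in N\cap B(k)^1$ is non-central. By 5.1.A, $N$ contains the $e$-th power of every deep element of $B(k)^1$. So it contains a non-central internal power $\varepsilon_1$ of $\varepsilon$.

2) *Elements of $N^\sharp$.* Let $\Sigma$ contain $\Sigma_0$, the primes that are not large, and those modulo which $\varepsilon_1$ is scalar. For $p\in\Sigma$, use 2.2.A to choose an open subgroup $U_p^0\subset(B^0_p)^1\cap\Gamma_p$ covered by boundedly many conjugates of $\varepsilon_1^{\pm1}$ under $(B^0_p)^1\cap\Gamma_p$. Let $x\in F^1$ lie in these subgroups. We claim that $y=x^e$ belongs to $N^\sharp$.

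Let $I$ consist of $\Sigma$ and the primes where $x$ is not integral. Put $U_p^0=SL_2(O_p)^m$ for $p\in I\setminus\Sigma$. Take $W$ so small that $W\cap(B_I^0)^1$ lies in the commutator subgroup of $U^0_I\cap y^{-1}U^0_Iy$. By 6.2.A, it suffices to show that $[k,y]\in N$ for adapted $k$.

Put $B=B(k)$, $N_B=N\cap B^1$ and
$$U=cU_I^0c^{-1}\times\prod_{p\notin I}SL_2(\mathfrak o_p).$$
Since $\varepsilon_1\in N_B$ commutes with $c$, Lemma 2.2.A gives $U\subset\bar N_B$. By 5.1.A, the extension of 4.1 is defined for $N_B$, $U$ and the primes above $\Sigma$. Its kernel is killed by $e$.

By (a) and 6.2.B there is $b\in U$ with $bjb^{-1}=j'$. This $b$ lies in the commutator subgroup of $U\cap y^{-1}Uy$. At $I$ this holds by the choice of $W$, and outside $I$ by perfectness.

The elements $s(kxk^{-1})$ and $\sigma(b)s(x)\sigma(b)^{-1}$ differ by an element of the kernel. Taking $e$-th powers gives
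$$s(kyk^{-1})=\sigma(b)s(y)\sigma(b)^{-1}.$$
The two homomorphisms $u\mapsto s(y)\sigma(u)s(y)^{-1}$ and $u\mapsto\sigma(yuy^{-1})$ on $U\cap y^{-1}Uy$ differ by a central character. So they agree at $b^{-1}$. Hence $s([k,y])=\sigma([k,y])$, which means that $[k,y]\in N_B$.

3) *The group $N^\sharp$ is $\Sigma$-open.* Take $\Sigma$ large enough for all three fields of 2.4. Every prime outside $\Sigma$ splits in one of them. At such a prime, $y$ is $\mathrm{diag}(\lambda1_m,\lambda^{-1}1_m)$ in an integral basis. By weak approximation, the valuation of $\lambda$ can be made arbitrarily large on any set of these primes.

The stabilizer of the germ of $N$ contains $\Gamma$ and all these $y$. So its closure contains all elementary matrices over $\mathbb A^\Sigma$, and hence $SL_n(\mathbb A^\Sigma)$. The stabilizer is therefore $\Sigma$-open. It normalizes $N^\sharp$, and 3.A applies.

*6.4 Proof of 6.A*

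By 6.3, Section 4 applies to $N$. In particular, $Q=Q(N)$ is abelian and generated by the symbols $c(a,b)$.

First we bound the exponent. We have $c(a,b)^2=\langle t,t'\rangle_P$, where $t,t'$ lie in one block $SL_2$ and $P$ contains their supports. Choose $k$ satisfying (a) at $\Sigma_0\cup P$, and conjugate $t_P,t'_P$ into $B(k)^1_P$. Approximate them adelically by $x,x'\in B(k)^1$. By continuity, $\langle t,t'\rangle_P=\varphi([x,x'])$, and $[x,x']$ is deep in $B(k)^1$. Theorem 5.1.A shows that $2e$ kills $Q$.

Now take finitely many generators $\langle t_i,t_i'\rangle$, with all supports in $P$. By the Grunwald–Wang theorem, $D$ has a cyclic maximal subfield $E$ split at $P$. The torus $T=E^1$ is isomorphic to $E^\times/K^\times$, so it has weak approximation. By 4.2.B, our generators equal $\langle y_i,u_i\rangle_{P_i}$ with pairwise disjoint sets $P_i$.

Dirichlet's theorem in $E$ gives $z\in T\cap\mathfrak G$ which is close to $u_i$ at each $P_i$, close to $1$ at $P$, and supported at just one new large prime $q$. Then
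$$1=\langle y_i,z\rangle=\langle y_i,u_i\rangle_{P_i}\langle y_i,z\rangle_q .$$
So all our generators lie in the image of the single homomorphism $\langle\,\cdot\,,z\rangle_q:T(O_q)\to Q$. This image has order at most $(2e)^n$. Every finitely generated subgroup of $Q$ satisfies this bound, so $Q$ is finite. $\square$

*6.5 Proof of 1.2.A*

Let $\Gamma$ be the ultrapower of the given arithmetic group. It has finite index in the norm one group $\Gamma_0$ of a standard order $\mathcal O$. Suppose that the widths of a sequence of elements tend to infinity, or are infinite, and let $g\in\Gamma$ be the class of this sequence. It is non-central.

Let $N$ be the abstract normal closure of $g$, and $N'$ the ultraproduct of the normal closures. Intersect $N$ with a standard finite index subgroup normal in $\Gamma_0$, and then intersect the finitely many $\Gamma_0$-conjugates of the result. This gives a non-central normal subgroup of $\Gamma_0$ contained in $N$. By 6.A, $N$ has finite index in $\Gamma\cap\bar N$.

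Let $\mathfrak n=\prod p^{a_p}$ be the smallest ideal modulo which $g$ is scalar. At $p$, write $g=\zeta+\pi^{a_p}X$, where $\pi$ is a uniformizer, $\zeta$ is a scalar and $X\in\mathcal O_p$ is non-scalar modulo $p$. For conjugates $g_i$ of $g$ and the corresponding conjugates $X_i$ of $X$, consider
$$(h_i)\longmapsto\pi^{-a_p}\Bigl(\prod_{i=1}^{n^2}[h_i,g_i]-1\Bigr).$$
This map has integral coefficients, and its differential at $1$ is $(Y_i)\mapsto\sum(Y_iX_i-X_iY_i)g_i^{-1}$.

Outside a standard set of primes, the $g_i$ can be chosen so that the differential is onto $\mathfrak{sl}_n(\mathbb F_p)$. At each remaining prime, compactness allows us to choose them so that its image contains a fixed lattice. Hensel's lemma, together with 2.2.A(ii) when $a_p=0$, shows that $\bar N$ contains the congruence subgroup $\Gamma(c\,\mathfrak n)$ for some standard $c\neq0$.

On the other hand, $g$ is central modulo $\mathfrak n$, with order dividing $n$. So $N'\subset\langle g\rangle\Gamma(\mathfrak n)$, and this group contains $\Gamma(c\,\mathfrak n)$ with finite index. Thus $N$ has finite index in $N'$.

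The internal set $N'$ is therefore the increasing union of the internal sets $S\cdot\mathrm{gcl}(g)^C$, for a finite set $S$ of coset representatives. By countable saturation, one standard $C$ suffices. It follows that $N=\mathrm{gcl}(g)^{C'}$ for a standard $C'$. So $\mathrm{gcl}(g)^{C'}$ is a subgroup in almost every coordinate, contrary to the choice of $g$. $\square$
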